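\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
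\newcommand{\nrd}{\mathrm{nrd}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\lcm}{\mathrm{lcm}}

\begin{document}

\title[Class group twists of fixed order]
{Non-vanishing of class group twists of fixed order via half-integral weight modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E$ be an elliptic curve over $\bQ$. The twists of its $L$-function by class group characters of imaginary quadratic fields govern its points over Hilbert class fields. In this paper we prove non-vanishing theorems for such twists when the order of the character is fixed. For every $E$ and all but finitely many prime powers $n$, infinitely many imaginary quadratic fields have a class group character of order $\lcm(2,n)$ whose twist has a simple central zero. If $E$ has analytic rank one, order $n$ occurs as well. We also prove the analogous result for non-zero central values of newforms of any even weight, under a condition on signs. Both results come from a theorem on an eigenform of half-integral weight: the greatest common divisor of its coefficients at the discriminants having an ideal class of order $n$ is bounded independently of $n$.
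\end{abstract}

\maketitle

\tableofcontents

\subsection{Introduction.}\

Let $f$ be a newform of weight $2k$ and trivial character, let $K$ be an imaginary quadratic field, and let $\chi$ be a character of its class group $\Cl_K$. The function $L(f/K,\chi,s)$ is self-dual with center $s=k$. Waldspurger \cite{Wa} expressed its central value by a toric period. In weight two, Gross and Zagier \cite{GZ} expressed its central derivative by the height of a Heegner point. We study the following question. \emph{Given $f$ and an integer $n$, are there infinitely many $K$ with a class group character $\chi$ of order exactly $n$ for which this value, or this derivative, is non-zero?} For $n\le 2$ the $L$-function is a product of two quadratic twists, and one can use the non-vanishing theorems of \cite{BFH}, \cite{MM} and \cite{FH}. For a general $f$ we know of no earlier answer for any $n>2$.\\

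Much is known when the order is not prescribed. Cornut and Vatsal \cite{CV} treat ring class characters of large $p$-power conductor over a fixed field. Michel and Venkatesh \cite{MV}, and Burungale and Tian \cite{BT}, find many non-vanishing class group twists when the discriminant is large, but they do not control the order of the characters. For Dirichlet characters of fixed order there are the theorems of Fearnley, Kisilevsky and Kuwata \cite{FKK} and of Kriz and Nordentoft \cite{KN}, with an algebraic counterpart due to Mazur and Rubin \cite{MR}. These works construct the character by choosing its ramified primes, and a class group character has none. The aim of this paper is to answer the question for all but finitely many orders of the form $2p^a$, with $p$ prime, and for all but finitely many orders $p^a$ when $L(f,s)$ itself has the required order of vanishing. We treat central values in every even weight, under a condition on signs, and central derivatives for every elliptic curve over $\bQ$.\\

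In section 1, we take a Hecke eigenform $g=\sum c(D)\e(Dz)$ of weight $k+\frac12$ attached to $f$. Let $I_n(g)$ be the ideal generated by those $c(D)$ for which $\bQ(\sqrt{-D})$ has an ideal class of order $n$. We prove that
\[
\bigcap_{n\ge1}I_n(g)\neq0
\]
(see Theorem \ref{ideal}). The ideal classes come from solutions of $t^2+y^2D=x^{2n}$ with $t$ prime to $x$. The sum of $c(D)$ over these solutions is computed by a polynomial in Hecke operators acting on a form of integral weight. Since $f$ is cuspidal, these polynomials fail to be multiplicative in the exponent, and the failure detects any coefficient of $g$ chosen in advance.\\

In section 2, we recall two theta liftings to which this applies. The coefficients of the first are sums of toric periods on a definite quaternion algebra. The coefficients of the second come from twisted traces of Heegner points. This section contains only known constructions, put in the form we need.\\

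In section 3, we prove the main theorem (Theorem \ref{main}). The periods over $K$ are the values $\chi(\Theta)$ of an element $\Theta$ of a group ring $\cO[\Cl_K]$. If $\chi$ has $p$-power order and $\fP$ is a prime above $p$, the square
\[
\xymatrix{
\cO[\Cl_K] \ar[r]^{\chi} \ar[d]_{\text{degree}} & \cO[\chi] \ar[d]\\
\cO \ar[r] & \cO[\chi]/\fP
}
\]
commutes. So it is enough to find fields $K$ which have an ideal class of order $p^a$ while the degree of $\Theta$ is prime to the \emph{same} prime $p$. Section 1 provides them for almost all $p$, and it provides a degree of bounded valuation for the other primes. As an application we determine the Mordell--Weil ranks of non-CM elliptic curves of analytic rank at most one over infinitely many Hilbert $p$-class fields of unbounded degree (see Corollary \ref{MW} for the precise hypotheses).\\

Several ingredients are old. The equation $t^2+y^2D=x^{2n}$ goes back to Nagell \cite{Nag}, and Yamamoto \cite{Yam} used auxiliary primes to force the exact order of the class. Hartung \cite{Har} obtained indivisibility of class numbers from sums over $t$. Ono and Skinner \cite{OS} studied half-integral weight forms modulo $p$ by multiplying them by theta series and applying the Chebotarev theorem as in \cite{Ser}. Balog and Ono \cite{BaO} combined divisibility of class numbers with the non-vanishing of quadratic twists of certain elliptic curves; we need in addition a bound for the $p$-adic valuation of the central value. A congruence with the untwisted value is also the tool of \cite{FKK}. The new step here is the identity (\ref{defect}) and its use in Theorem \ref{ideal}.\\

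We do not settle the question for every order. The congruence loses its force when the order has, for instance, two distinct odd prime factors. Remark \ref{limits} lists the cases which remain open.

\section{Fourier coefficients of half-integral weight at discriminants with an ideal class of given order}

In the whole paper $\e(z)=e^{2\pi iz}$, and $f=\sum a_j\e(jz)$ is a normalized newform of weight $2k\ge2$ on $\Gamma_0(N)$. We denote by $\cO$ the ring of integers of a number field in $\bC$ which contains the $a_j$. Spaces of modular forms are denoted by $\cM$, and in half-integral weight we follow the conventions of \cite{Shm}. We first define the ideals $I_n(g)$ and describe a supply of ideal classes of order $n$. We then attach a form of integral weight to this supply and study it with Hecke operators.

\subsection{Lifts of half-integral weight}\

We need the Hecke relations only at the primes in one arithmetic progression.

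\begin{defn}\label{lift}
A \emph{lift} of $f$ is a non-zero form
\[
g=\sum_{D\ge1}c(D)\e(Dz)\in\cM_{k+\frac12}(\Gamma_1(N_0)),\qquad 4N\mid N_0,\quad c(D)\in\cO,
\]
such that for every prime $q\equiv1\pmod{N_0}$ and every $D\ge1$
\begin{equation}\label{hecke}
c(q^2D)+\Big(\frac{-D}{q}\Big)q^{k-1}c(D)+q^{2k-1}c(D/q^2)=a_q\,c(D).
\end{equation}
Here $c(x)=0$ if $x$ is not a positive integer.
\end{defn}

\begin{defn}
For $n\ge1$, let $\cD_n$ be the set of positive integers $D$ such that the class group of the field $\bQ(\sqrt{-D})$ has an element of order $n$. We let $I_n(g)$ be the ideal of $\cO$ generated by the $c(D)$ with $D\in\cD_n$.
\end{defn}

For the rest of section 1 we fix a lift $g$ and an integer $D_0$ with $c(D_0)\neq0$, and we put $K_0=\bQ(\sqrt{-D_0})$. We also fix a prime $q\nmid D_0$ with
\begin{equation}\label{choiceq}
q\equiv1\pmod{N_0},\qquad q=\pi\bar\pi,\quad \pi\in\bZ[\sqrt{-D_0}].
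\end{equation}
There are infinitely many such primes: take those which split completely in $\bQ(\mu_{N_0})$ and in the ring class field of $\bZ[\sqrt{-D_0}]$. Note that $q\ge5$ and that $q$ does not depend on $n$.

\subsection{Ideal classes of given order}\

Let $n\ge1$ and put $m=6n$. We define integers $t_0$ and $y$ by
\[
\gamma_0:=\pi^{2m-2}=t_0+y\sqrt{-D_0},\qquad\text{so that}\qquad t_0^2+y^2D_0=q^{2m-2}.
\]
The primes $(\pi)$ and $(\bar\pi)$ of $K_0$ are distinct, so $\pi$ divides neither $\gamma_0+\bar\gamma_0$ nor $\gamma_0-\bar\gamma_0$. Hence $q\nmid t_0y$. The next lemma is a variant of the method of \cite{Yam}.

\begin{lem}\label{classes}
There is an integer $M>q^{4m}$, prime to $2qt_0yD_0$, with the following property. Put $\nu=t_0^2q^{2-2m}\in(\bZ/M\bZ)^\times$. If $t,D,x$ are positive integers with
\[
t^2+y^2D=x^{2n},\qquad \gcd(x,2tM)=1,\qquad t^2\equiv\nu x^{2n}\pmod M,
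\]
then $D\in\cD_n$.
\end{lem}

\begin{proof}
For a prime $\ell\mid n$, put $\ell'=\ell$ if $\ell$ is odd and $\ell'=4$ if $\ell=2$. Then $\ell'$ does not divide $2m-2=12n-2$. The element $z_0=\gamma_0/\bar\gamma_0$ has valuation $2m-2$ at $(\pi)$. The ramification index of $(\pi)$ in $K_0(\mu_{6\ell'})$ is $q-1$ if $\ell=q$ and is $1$ otherwise, so it is prime to $\ell$. Hence $z_0$ is not an $\ell'$-th power in $K_0(\mu_{6\ell'})$. By the Chebotarev theorem there is a prime $r_\ell\equiv1\pmod{6\ell'}$, split in $K_0$ and not dividing $2qt_0yD_0$, such that $z_0$ is not an $\ell'$-th power modulo a prime of $K_0$ above $r_\ell$. Let $M>q^{4m}$ be prime to $2qt_0yD_0$ and divisible by every $r_\ell$. Since $z_0+z_0^{-1}=4t_0^2q^{2-2m}-2$, neither root of
\begin{equation}\label{quad}
Z^2-(4\nu-2)Z+1
\end{equation}
in $\bF_{r_\ell}$ is an $\ell'$-th power.

Now let $t,D,x$ be as in the statement, and put $K=\bQ(\sqrt{-D})$ and $\gamma=t+y\sqrt{-D}$. A common prime factor of $\gamma$ and $\bar\gamma$ would divide both $2t$ and $x$. So there is none, and $(\gamma)=\fa^{2n}$ for an ideal $\fa$ of the maximal order of $K$. Let $h\mid 2n$ be the order of the class of $\fa$. It suffices to show that $n\mid h$.

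If not, then $\ell'$ divides $2n/h$ for some prime $\ell\mid n$. Thus $\gamma$ is a unit times an $\ell'$-th power, and $z=\gamma/\bar\gamma$ is a sixth root of unity times an $\ell'$-th power in $K$. Modulo $r=r_\ell$ we have
\[
-y^2D\equiv t^2(1-\nu^{-1})\equiv-y^2D_0\,(t/t_0)^2 ,
\]
which is a non-zero square. So $r$ splits in $K$. Modulo a prime above $r$, the element $z$ is a root of (\ref{quad}), because $z+z^{-1}=4t^2x^{-2n}-2$. It is also an $\ell'$-th power in $\bF_r$, because $r\equiv1\pmod{6\ell'}$. This is a contradiction.
\end{proof}

\subsection{An auxiliary form of integral weight}\

We keep $n,m,y,M,\nu$ as above. Here we express sums of $c(D)$ over the solutions in Lemma \ref{classes} by Hecke operators.

\begin{defn}
For positive integers $u$ and $A$ with $\gcd(A,M)=1$, we put
\[
b_u(A):=\sum_{\substack{t\ge1,\ \gcd(t,u)=1\\ t^2\equiv\nu A\ (\mathrm{mod}\ M)}}c\Big(\frac{A-t^2}{y^2}\Big),
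\qquad
G:=\sum_{\gcd(A,M)=1}b_1(A)\,\e(Az).
\]
We call a prime $s$ \emph{allowed} if $s\equiv1\pmod{N_0}$ and $s\nmid My$.
\end{defn}

The prime $q$ is allowed. For an allowed prime $s$ we define monic polynomials $S_{s,j}\in\bZ[X]$ of degree $j$ by
\[
\sum_{j\ge0}S_{s,j}(X)\,Y^j=(1-XY+s^kY^2)^{-1}.
\]
We write $\Lambda(G')$ for the coefficient of $\e(z)$ in a modular form $G'$.

\begin{lem}\label{modular}
The series $G$ lies in a sum of spaces $\cM_{k+1}(\Gamma_0(N_1),\varepsilon)$, where every prime factor of $N_1$ divides $N_0My$ and the characters $\varepsilon$ are defined modulo $N_0$. In particular, for an allowed prime $s\neq q$ and $i,j\ge0$,
\begin{equation}\label{first}
b_1(q^is^j)=\Lambda\big(S_{q,i}(T_q)\,S_{s,j}(T_s)\,G\big).
\end{equation}
\end{lem}

\begin{proof}
For a character $\psi$ modulo $M$, the series $\theta_\psi=\sum_{t\ge1}\psi(t)^2\e(t^2z)$ has weight $\frac12$ and character $\psi^2$. By orthogonality of characters,
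\[
G=\frac1{\#(\bZ/M\bZ)^\times}\sum_\psi\bar\psi(\nu)\,\big(g(y^2z)\,\theta_\psi(z)\big)\otimes\bar\psi ,
\]
where $\otimes\bar\psi$ multiplies the $A$-th coefficient by $\bar\psi(A)$. Write $g$ as a sum of forms with characters $\varepsilon_0$ modulo $N_0$. The corresponding term has weight $k+1$ and character $\varepsilon_0(\frac{-4}{\cdot})^{k+1}\psi^2\bar\psi^2$, and its level involves only primes dividing $N_0My$. This proves the first claim. Since $\varepsilon(s)=1$ for allowed $s$, the operator $T_{s^j}$ acts on these spaces as $S_{s,j}(T_s)$, which gives (\ref{first}).
\end{proof}

\begin{lem}\label{isolate}
We have $b_1(q^j)=0$ for $0\le j<2m-2$, and $b_1(q^{2m-2})=c(D_0)$.
\end{lem}

\begin{proof}
Let $j\le2m-2$, and let $t$ give a non-zero term of $b_1(q^j)$. Then $t^2<q^j$ and $t^2q^{2m-2}\equiv t_0^2q^j\pmod M$. Both sides lie between $0$ and $M$, so they are equal. As $q\nmid t_0$, this forces $j=2m-2$ and $t=|t_0|$. The corresponding term is $c(D_0)$.
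\end{proof}

\begin{lem}\label{recursion}
Let $s$ be an allowed prime, let $s\nmid uA$ and $\gcd(A,M)=1$, and let $j\ge4$. Then
\begin{equation}\label{rec}
b_{us}(s^jA)-s^{k-1}b_{us}(s^{j-2}A)=b_u(s^jA)-a_s\,b_u(s^{j-2}A)+s^{2k-1}b_u(s^{j-4}A).
\end{equation}
\end{lem}

\begin{proof}
The difference $b_u(s^jA)-b_{us}(s^jA)$ consists of the terms with $t=st'$. It is therefore the sum of $c(s^2D)$, where $D=(s^{j-2}A-t'^2)/y^2$ and $t'$ runs through the index set of $b_u(s^{j-2}A)$. Since $s\nmid y$, the numbers $c(s^2D)$, $c(D)$, $c(D/s^2)$ all vanish unless $D$ is a positive integer. In that case we apply (\ref{hecke}). The symbol $(\frac{-D}{s})$ is $1$ if $s\nmid t'$ and is $0$ otherwise. Since $j\ge4$, we have $s^2\mid D$ exactly when $s\mid t'$. Hence the sum equals
\[
a_s\,b_u(s^{j-2}A)-s^{k-1}b_{us}(s^{j-2}A)-s^{2k-1}b_u(s^{j-4}A),
\]
which is (\ref{rec}).
\end{proof}

\begin{defn}
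For an allowed prime $s$ and $j\in\{m,2m\}$, we put
\[
F_{s,j}:=\sum_{i=0}^{j/2-n-1}s^{(k-1)i}\big(S_{s,j-2i}-a_sS_{s,j-2i-2}+s^{2k-1}S_{s,j-2i-4}\big)\in\cO[X].
\]
\end{defn}

\begin{prop}\label{member}
For every allowed prime $s\neq q$, the numbers
\[
\Lambda\big(F_{q,2m}(T_q)\,G\big)\qquad\text{and}\qquad\Lambda\big(F_{q,m}(T_q)\,F_{s,m}(T_s)\,G\big)
\]
lie in $I_n(g)$.
\end{prop}

\begin{proof}
For any allowed prime $s$, write $F_{s,j}=\sum_i\kappa_{s,j,i}S_{s,i}$. Multiply (\ref{rec}), with $j-2i$ in place of $j$, by $s^{(k-1)i}$, and sum over $0\le i\le j/2-n-1$. The least exponent used is $2n+2\ge4$. The left side telescopes, and we obtain
\begin{equation}\label{tele}
b_{us}(s^jA)-s^{(k-1)(j/2-n)}\,b_{us}(s^{2n}A)=\sum_i\kappa_{s,j,i}\,b_u(s^iA).
\end{equation}
By (\ref{first}) and by (\ref{tele}) at the prime $q$ with $u=A=1$, the first number is a $\bZ$-linear combination of $b_q(q^{2m})$ and $b_q(q^{2n})$.

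The second number is $\sum_{i,i'}\kappa_{q,m,i}\,\kappa_{s,m,i'}\,b_1(q^is^{i'})$. We apply (\ref{tele}) first at the prime $s$, with $u=1$ and $A=q^i$, and then at the prime $q$, with $u=s$ and $A\in\{s^m,s^{2n}\}$. The result is a $\bZ$-linear combination of the $b_{qs}(q^is^{i'})$ with $i,i'\in\{m,2n\}$.

All these exponents are multiples of $2n$. So each non-zero term $c(D)$ of these sums comes from a triple $(t,D,x)$ as in Lemma \ref{classes}, and has $D\in\cD_n$.
\end{proof}

\subsection{A non-zero element common to all the ideals $I_n(g)$}\

We now let $T_s$ tend $p$-adically to $T_q$ in Proposition \ref{member}.

\begin{thm}\label{ideal}
Let $g$ be a lift of $f$. Let $D_0$ and $q$ be as above, and put
\[
C_q:=(q^k+q^{k-1}-a_q)\,c(D_0).
\]
Then $C_q\in I_n(g)\cO_\fp$ for every $n\ge1$ and every prime $\fp\nmid q$ of $\cO$. Moreover $\bigcap_{n\ge1}I_n(g)\neq0$.
\end{thm}

\begin{proof}
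Write $S_j=S_{q,j}$. For $j\in\{m,2m\}$ we have $j/2-n-1\ge1$, so
\[
F_{q,j}=S_j+(q^{k-1}-a_q)S_{j-2}+(\text{terms of degree}\le j-4).
\]
We also have the usual relation $S_m^2=\sum_{i=0}^mq^{ki}S_{2m-2i}$. It follows that
\begin{equation}\label{defect}
F_{q,m}^2-F_{q,2m}=(q^k+q^{k-1}-a_q)\,S_{2m-2}+(\text{terms of degree}<2m-2).
\end{equation}
The terms of lower degree are combinations of the $S_j$ with $j<2m-2$. So (\ref{first}) and Lemma \ref{isolate} give
\begin{equation}\label{Cq}
\Lambda\big(F_{q,m}(T_q)^2\,G\big)-\Lambda\big(F_{q,2m}(T_q)\,G\big)=C_q .
\end{equation}

Let $\fp$ lie above $p\neq q$, and choose an isomorphism $\bC\cong\overline{\bQ}_p$ inducing $\fp$. Write $G=\sum_iG_i$, where $T_sG_i=\lambda_i(s)G_i$ for all primes $s\nmid N_0My$. Each system $\lambda_i$, like the system $(a_s)$, is given by the traces of Frobenius in a continuous $p$-adic representation of $\Gal(\overline{\bQ}/\bQ)$ unramified outside $pN_0My$. This is Deligne's theorem \cite{Del} for cusp forms, and for Eisenstein series the representation is a sum of two characters. All these representations are unramified at $q$, and so are the $p$-adic and the mod $N_0$ cyclotomic characters. By the Chebotarev theorem there is a sequence of allowed primes $s\neq q$ along which
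\[
s\to q,\qquad a_s\to a_q,\qquad \lambda_i(s)\to\lambda_i(q)\quad\text{for all }i
\]
in $\overline{\bQ}_p$. The coefficients of $F_{s,m}$ are fixed polynomials in $s$ and $a_s$. Hence
\[
\Lambda\big(F_{q,m}(T_q)F_{s,m}(T_s)G\big)=\sum_iF_{q,m}(\lambda_i(q))\,F_{s,m}(\lambda_i(s))\,\Lambda(G_i)
\]
tends to $\Lambda(F_{q,m}(T_q)^2G)$. The ideal $I_n(g)\cO_\fp$ is closed. By Proposition \ref{member} it contains both terms on the left of (\ref{Cq}), so it contains $C_q$.

Deligne's bound $|a_q|\le2q^{k-1/2}$ shows that $C_q\neq0$. If $q_1\neq q_2$ are two primes as in (\ref{choiceq}), then $C_{q_1}C_{q_2}$ lies in $I_n(g)\cO_\fp$ for all $\fp$ and all $n$. So it lies in every $I_n(g)$.
\end{proof}

\begin{rmk}
The factor $q^k+q^{k-1}-a_q$ vanishes for the Eisenstein eigenvalues $a_q=q+1$ in weight $2k=2$. This is as it should be. The corresponding coefficients of weight $\frac32$ are class numbers, and on $\cD_n$ these are divisible by $n$.
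\end{rmk}

\section{Theta liftings attached to toric periods and to Heegner points}

We now construct the two lifts which will be used in section 3. For a fundamental discriminant $d$, with $d=1$ allowed, let $\chi_d$ be the character of $\bQ(\sqrt d)$ and let $f_d$ be the newform attached to $f\otimes\chi_d$. We say that $d$ is \emph{split} if $\chi_d(r)=1$ for all primes $r\mid2N$. For an imaginary quadratic field $K$ we put
\[
\eta:=\chi_d\circ\mathrm{N}_{K/\bQ}.
\]
If $\eta$ is unramified, we regard it as a character of $\Cl_K$. It has order $2$ unless $d=1$ or $K=\bQ(\sqrt d)$. We write $w(f)$ for the sign of the functional equation of $L(f,s)$, and $w(f/K)$ for that of $L(f/K,1,s)$. For split $d$ we have $w(f_d)=\sgn(d)w(f)$. We will use the following results on quadratic twists.

\begin{thm}\label{twists}
Let $\Sigma$ be a finite set of primes containing those dividing $N$.

\emph{(1)} \emph{(\cite{BFH})} There is a quadratic field $\bQ(\sqrt d)$ in which all primes of $\Sigma$ split, such that $L(f_d,k)\neq0$. There is another such field for which $L(f_d,s)$ has a simple zero at $s=k$.

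\emph{(2)} \emph{(\cite[Theorem B]{FH})} If $w(f_{d_1})=1$, then there are infinitely many $d$ such that $\chi_d$ and $\chi_{d_1}$ have the same local components at $\Sigma\cup\{\infty\}$ and $L(f_d,k)\neq0$.
\end{thm}

\subsection{The lifting from a definite quaternion algebra}\

In this subsection we assume that
\begin{equation}\label{sign}
w(f/K_1)=+1\quad\text{for some imaginary quadratic field }K_1,
\end{equation}
and we fix a split $d$ with $L(f_d,k)\neq0$. Condition (\ref{sign}) holds, for example, if some prime divides $N$ exactly once: take $K_1$ inert at that prime and split at the other primes dividing $N$. The lift below is a form of the theta series of Gross \cite{Gr}.

Let $\sigma$ be the automorphic representation of $\mathrm{PGL}_2$ attached to $f_d$. We recall the theorem of Waldspurger \cite{Wa}, together with the local results of Tunnell and Saito (see \cite[Theorems 1.3 and 1.4]{YZZ}).

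\begin{thm}\label{wald}
Let $K$ be an imaginary quadratic field and $\chi$ a character of $\Cl_K$. Then $L(f_d/K,\chi,k)\neq0$ if and only if there is a definite quaternion algebra $B\supset K$ over $\bQ$, to which $\sigma$ has a Jacquet--Langlands transfer $\sigma^B$, such that
\[
\Phi\longmapsto\int_{K^\times\bA^\times\backslash\bA_K^\times}\Phi(t)\chi(t)\,dt
\]
is not identically zero on $\sigma^B$.
\end{thm}

The sign $w(f_d/K)$ is a product of local signs. Each of them depends only on the local components of $\sigma$ and $K$, and it equals $1$ where $\sigma$ is a principal series. Since $d$ is split, $w(f_d/K)=w(f/K_1)=1$ for every imaginary quadratic $K$ which has the same completions as $K_1$ at the primes dividing $2N$. Also $w(f_d)=1$. So Theorem \ref{twists}(2), applied to $f_d$, gives an imaginary quadratic field $K_0$ with
\begin{equation}\label{seed}
L(f_d/K_0,1,k)\neq0,\qquad K_0\otimes\bQ_r\cong\bQ_r(\sqrt d)\quad\text{for all }r\mid d .
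\end{equation}
Let $B\supset K_0$ be given by Theorem \ref{wald}. Let $V\subset B$ be the space of elements of trace zero, and choose $X_0\in K_0\cap V$ such that $D_0=\nrd(X_0)$ is a positive integer. A hat denotes finite adelic points.

Let $\cP$ be the space of homogeneous harmonic polynomials of degree $k-1$ on $V$. The finite part of $\sigma^B$ is realized, over a number field, in the space of locally constant functions
\[
\phi:\hat B^\times/\hat\bQ^\times\to\cP,\qquad \phi(\beta x)(\beta X\beta^{-1})=\phi(x)(X)\quad(\beta\in B^\times).
\]
The associated automorphic forms are $b\mapsto\phi(b_{\mathrm{fin}})(b_\infty Xb_\infty^{-1})$. Up to a scalar, evaluation at $X_0$ is the only functional on $\cP$ which is invariant under $K_{0,\infty}^\times$. So there is such a $\phi$, with values defined over a number field, for which
\begin{equation}\label{period}
\int_{K_0^\times\hat\bQ^\times\backslash\hat K_0^\times}\phi(t)(X_0)\,dt\neq0 .
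\end{equation}

Let $U=\prod_rU_r\subset\hat B^\times$ be a compact open subgroup fixing $\phi$, with $U_5$ a pro-$5$ group. The group $B^\times/\bQ^\times$ has no element of order $5$, and its stabilizers on $\hat B^\times/\hat\bQ^\times U$ are finite $5$-groups. So it acts freely there. Fix a maximal order $R\subset B$. Let $\Sigma$ be a finite set of primes, containing the divisors of $2NdD_0$, such that $U_r=R_r^\times$ and $X_0\in R_r\cong M_2(\bZ_r)$ for $r\notin\Sigma$.

We define a compact open set $\Omega=\prod_r\Omega_r\subset\hat V$, stable under conjugation by $U$. For $r\notin\Sigma$ we put $\Omega_r=V_r\cap R_r$. For $r\in\Sigma$, the $U_r$-orbit of $X_0$ is compact and open in the quadric $\nrd=D_0$. We take for $\Omega_r$ a stable compact open neighborhood of this orbit, so small that it meets the quadric only in the orbit and $\nrd(\Omega_r)\subset D_0\bZ_r^{\times2}$. Then the elements of $\Omega$ of norm $D_0$ form a single $U$-orbit. At the primes outside $\Sigma$ this holds because $r\nmid2D_0$.

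\begin{defn}
For $D\ge1$, let $\cX_D$ be the finite set of $B^\times$-orbits of pairs
\[
(X,x)\in V\times\hat B^\times/\hat\bQ^\times U\qquad\text{with}\qquad\nrd(X)=D,\quad x^{-1}Xx\in\Omega .
\]
For $\xi=(X,x)\in\cX_D$ we put $\phi(\xi)=\phi(x)(X)$.
\end{defn}

After enlarging $\cO$ and scaling $\phi$, we have $\phi(\xi)\in\cO$ for all $\xi$ and all $D$, since these are values of finitely many polynomials on finitely many lattices. Let $K=\bQ(\sqrt{-D})$, embedded in $B$ by $\sqrt{-D}\mapsto X$. The group $\hat K^\times$ acts on $\cX_D$ by $t\cdot(X,x)=(X,tx)$. The stabilizer of $(X,x)$ is $K^\times\hat\bQ^\times(\hat K^\times\cap xUx^{-1})$, whose image in $\Cl_K$ is trivial.

\begin{prop}\label{torlift}
The series $g=\sum_{D\ge1}c(D)\e(Dz)$ with $c(D)=\sum_{\xi\in\cX_D}\phi(\xi)$ is a lift of $f$. If $c(D)\neq0$, then $\eta$ is unramified over $\bQ(\sqrt{-D})$.
\end{prop}

\begin{proof}
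Let $x_1,\dots,x_h$ represent $B^\times\backslash\hat B^\times/\hat\bQ^\times U$. Since $B^\times/\bQ^\times$ acts freely,
\[
g=\sum_{i=1}^h\ \sum_{X\in V\cap x_i\Omega x_i^{-1}}\phi(x_i)(X)\,\e(\nrd(X)z).
\]
This is a sum of ternary theta series with harmonic coefficients and integral exponents. So $g\in\cM_{k+\frac12}(\Gamma_1(N_0))$ for some $N_0$ (see \cite[\S2]{Shm}). We take $N_0$ divisible by $4Nd$ and by high powers of the primes in $\Sigma$. The set $\cX_{D_0}$ is the orbit of $(X_0,1)$ under $\hat K_0^\times$, so $c(D_0)\neq0$ by (\ref{period}). If $\cX_D$ is not empty, then $\bQ(\sqrt{-D})$ has the same completions as $K_0$ at $\Sigma$. So $\eta$ is unramified by (\ref{seed}).

Let $q\equiv1\pmod{N_0}$ be prime. Then $q\Omega_r=\Omega_r$ for all $r\neq q$. Let $X\in V_q$ have norm $D\in\bZ_q$. Among the $q+1$ maximal orders adjacent to $R_q$ in the tree, the number containing $X$ is
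\begin{equation}\label{tree}
1_{R_q}(qX)+\Big(\frac{-D}{q}\Big)1_{R_q}(X)+q\,1_{R_q}(X/q).
\end{equation}
Indeed, if $X\in qR_q$, all $q+1$ orders contain it. If $X\in R_q\setminus qR_q$, we are counting the $1+(\frac{-D}q)$ stable lines of $X$ modulo $q$. If $X\in q^{-1}R_q\setminus R_q$, then $R_q$ is at distance one from the subtree of orders containing $X$. In the remaining case it is farther away.

The sum of $\phi$ over the $q+1$ neighbors of $x$ at $q$ is $q^{1-k}a_q\phi(x)$, because $\chi_d(q)=1$. Insert this in the definition of $c(D)$, exchange the roles of $x$ and its neighbor, and use (\ref{tree}). Since $\phi(x)$ is homogeneous of degree $k-1$, we get
\[
q^{1-k}a_q\,c(D)=q^{1-k}c(q^2D)+\Big(\frac{-D}{q}\Big)c(D)+q^k\,c(D/q^2).
\]
This is (\ref{hecke}).
\end{proof}

\subsection{The lifting from Heegner points}\

In this subsection $f$ is the newform of an elliptic curve $E/\bQ$, so that $k=1$. We fix a split $d$ such that $L(f_d,s)$ has a simple zero at $s=1$, and a parametrization $X_0(N)\to E$ sending $\infty$ to $0$.

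Let $K$ be an imaginary quadratic field in which all primes dividing $2N$ split. Let $H$ be its Hilbert class field, and identify $\Gal(H/K)$ with $\Cl_K$. For a Heegner point $P\in E(H)$ of conductor one and a character $\chi$ of $\Cl_K$, put $P_\chi=\sum_\tau\chi(\tau)^{-1}P^\tau$.

\begin{thm}[\cite{GZ}]\label{GZ}
The function $L(f/K,\chi,s)$ vanishes at $s=1$. The zero is simple if and only if $P_\chi\neq0$ in $E(H)\otimes\bC$.
\end{thm}

Let $W\in E(\overline\bQ)$ be a point on which $\Gal(\overline\bQ/K)$ acts through $\chi_d$. We put
\[
W^+:=W+\sgn(d)\overline W,
\]
where the bar is complex conjugation. Then $\Gal(\overline\bQ/\bQ)$ acts on $W^+$ through $\chi_d$, so $W^+\in E(\bQ(\sqrt d))$.

By Theorem \ref{twists}(1) there is a fundamental discriminant $d_0$, with $\chi_{d_0}(r)=1$ for all primes $r\mid2Nd$, such that $L(f_{d_0},1)\neq0$. Comparing signs gives $dd_0<0$. Put $D_0=-dd_0$ and $K_0=\bQ(\sqrt{-D_0})$. Then $L(f/K_0,\eta,s)=L(f_d,s)L(f_{d_0},s)$ has a simple zero, so the point $P_\eta$ of $K_0$ has infinite order. The Galois group of $\bQ$ acts on $P_\eta-\sgn(d)\overline{P_\eta}$ through $\chi_{d_0}$. Since $L(f_{d_0},1)\neq0$, this point is torsion by Kolyvagin's theorem \cite{Kol}. Hence $P_\eta^+$ has infinite order. We fix a homomorphism
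\[
\lambda:E(\bQ(\sqrt d))\to\bZ
\]
which does not vanish on it.

Let $\rho$ modulo $2N$ be the square root of $-D_0$ modulo $4N$ which corresponds to the chosen Heegner point of $K_0$. Let $D\equiv D_0\pmod{8Nd^2}$ be positive. We denote by $\cQ_D$ the set of integral binary quadratic forms $[Q_0,Q_1,Q_2]$ of discriminant $-D$, positive or negative definite, with $N\mid Q_0$ and $Q_1\equiv\rho\pmod{2N}$. Let $z_Q\in X_0(N)$ be the image of the root of $Q$ in the upper half plane, and let $\chi_d(Q)$ be the genus character. Since $-D\equiv1\pmod 8$, no $z_Q$ is an elliptic point.

\begin{defn}
For positive $D\equiv D_0\pmod{8Nd^2}$, we let $Z(D)\in E(\overline\bQ)$ be the image of the divisor
\[
\sum_{Q\in\cQ_D/\Gamma_0(N)}\chi_d(Q)\big((z_Q)-(\infty)\big).
\]
For all other $D$ we put $Z(D)=0$.
\end{defn}

\begin{prop}\label{heeglift}
The series $g=\sum_{D\ge1}c(D)\e(Dz)$ with $c(D)=\lambda(Z(D))$ is a lift of $f$. If $c(D)\neq0$ and $K=\bQ(\sqrt{-D})$, then all primes dividing $2N$ split in $K$, the character $\eta$ is unramified, and $c(D)$ is a $\bZ$-linear combination of numbers $\lambda(P_\eta^+)$ for Heegner points $P$ of conductor one of $K$.
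\end{prop}

\begin{proof}
The congruence on $D$ shows that the primes dividing $2N$ split in $K$ and that $-D/d$ is prime to $d$. So $\eta$ is unramified, and the order of discriminant $-D$ has conductor prime to $2Nd$.

Group the positive definite forms of $\cQ_D$ by their content. Each group contributes, up to sign, the $\eta$-twisted trace to $K$ of a Heegner point of some conductor prime to $N$. By the norm relations (see \cite[Proposition 3.10]{Dar}), this trace is an integer multiple of $P_\eta$ for a point $P$ of conductor one. Replacing $[Q_0,Q_1,Q_2]$ by $[-Q_0,Q_1,-Q_2]$ conjugates $z_Q$ and multiplies $\chi_d(Q)$ by $\sgn(d)$. So $Z(D)$ is a $\bZ$-linear combination of points $P_\eta^+$, and in particular $c(D)$ is defined. For $D=D_0$ there is only one group, so $c(D_0)\neq0$.

The twisted Heegner divisors, taken for all $D$ and $\rho$, are the coefficients of a vector-valued cusp form of weight $\frac32$ with values in $J_0(N)(\bQ(\sqrt d))\otimes\bC$. This is the theorem of Gross, Kohnen and Zagier for $d=1$ (\cite{GKZ}, \cite{Bor}), and of Bruinier and Ono in general \cite[\S6]{BrO}. We obtain $g$ from it by taking one component, applying a linear functional, rescaling the variable and restricting to an arithmetic progression. So $g\in\cM_{\frac32}(\Gamma_1(N_0))$ for some multiple $N_0$ of $8Nd^2$. Finally, for $q\equiv1\pmod{N_0}$ the action of $T_q$ on Heegner divisors (\cite{GKZ}, \cite[\S7]{BrO}), which is again the count (\ref{tree}), gives
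\[
a_qZ(D)=Z(q^2D)+\Big(\frac{-D}{q}\Big)Z(D)+qZ(D/q^2).
\]
This is (\ref{hecke}) for $k=1$.
\end{proof}

\section{Non-vanishing of twists by class group characters of fixed order}

We treat two cases in parallel.
\begin{quote}
\emph{The even case.} The newform $f$ satisfies (\ref{sign}), $d$ is split, and $L(f_d,k)\neq0$.
\end{quote}
\begin{quote}
\emph{The odd case.} The newform $f$ belongs to an elliptic curve $E/\bQ$, $d$ is split, and $L(f_d,s)$ has a simple zero at $s=1$.
\end{quote}
In each case a suitable $d$ exists by Theorem \ref{twists}(1).

\subsection{Characters of $p$-power order}\

We show that each order at which a twist vanishes too much contributes a factor above $p$ to a coefficient of the lift.

\begin{defn}
Let $K$ be an imaginary quadratic field over which $\eta$ is unramified. A character $\chi$ of $\Cl_K$ is \emph{good} if $L(f/K,\eta\chi,s)$ has order $0$ at $s=k$ in the even case, and order $1$ in the odd case. If $\chi$ has $p$-power order, we let $J(\chi)$ be the set of $i\ge0$ such that some power of $\chi$ has order $p^i$ and is not good.
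\end{defn}

\begin{lem}\label{torsion}
There is an integer $e_0\ge1$ which kills $E(H)_{\mathrm{tors}}$ for every elliptic curve $E/\bQ$ and the Hilbert class field $H$ of every imaginary quadratic field.
\end{lem}

\begin{proof}
Write $E(H)_{\mathrm{tors}}\cong\bZ/u\bZ\times\bZ/uu'\bZ$. The Weil pairing gives $\mu_u\subset H$. Every abelian quotient of the generalized dihedral group $\Gal(H/\bQ)$ is killed by $2$, so $u\mid24$. The group $uE(H)_{\mathrm{tors}}$ is cyclic of order $u'$ and stable under $\Gal(\overline\bQ/\bQ)$. So $u'\le163$ by the theorems of Mazur and Kenku (\cite{Maz}, \cite{Ken}).
\end{proof}

\begin{prop}\label{few}
In each of the two cases there is an integer $C\ge1$, depending only on $f$ and $d$, with the following property. For every prime $p$ and every $n\ge1$ there are infinitely many imaginary quadratic fields $K$ such that
\begin{quote}
\emph{(1)} $\eta$ is unramified and $\Cl_K$ has an element of order $n$;

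\emph{(2)} $\#J(\chi)\le v_p(C)$ for every character $\chi$ of $\Cl_K$ of $p$-power order.
\end{quote}
\end{prop}

\begin{proof}
It suffices to find one $K$ for each $p$ and $n$, since we may replace $n$ by its multiples. Let $g$ be the lift of Proposition \ref{torlift} or \ref{heeglift}. By Theorem \ref{ideal} there is a non-zero $C_0\in\bigcap_nI_n(g)$. Let $\fp$ be a prime of $\cO$ above $p$, with normalized valuation $v_\fp$. Then there is $D\in\cD_n$ with
\begin{equation}\label{small}
v_\fp(c(D))\le v_\fp(C_0).
\end{equation}
The field $K=\bQ(\sqrt{-D})$ satisfies (1). Let $\chi$ be a character of $\Cl_K$ of order $p^a$, and let $\zeta$ be a root of unity of order $p^a$.

\emph{The even case.} We take for $C$ the absolute value of the norm of $C_0$, so that $v_\fp(C_0)\le v_p(C)$. By (\ref{small}) there is a $\hat K^\times$-orbit in $\cX_D$ on which the sum of $\phi$ has valuation at most $v_p(C)$. Let $\xi$ be a point of this orbit, and let $t$ run through $\hat K^\times$ modulo the stabilizer of $\xi$. The character $\chi$ is trivial on the stabilizer. Write $\chi(t)=\zeta^{j(t)}$ with $j(t)\ge0$, and put
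\[
\Theta(Y):=\sum_t\phi(t\xi)\,Y^{j(t)}\in\cO[Y],\qquad\text{so that}\qquad v_\fp(\Theta(1))\le v_p(C).
\]
Up to a positive factor, $\Theta(\zeta^u)$ is the period against $\chi^u$ of a vector of $\sigma^B$. Since $L(f_d/K,\chi^u,s)=L(f/K,\eta\chi^u,s)$, Theorem \ref{wald} shows that $\Theta(\zeta^u)=0$ whenever $\chi^u$ is not good. Hence $0\notin J(\chi)$, and for each $i\in J(\chi)$ the polynomial $\Theta$ vanishes at a root of unity of order $p^i>1$.

The minimal polynomials of these roots over the fraction field of $\cO$ are distinct monic elements of $\cO[Y]$. So their product divides $\Theta$ in $\cO[Y]$. The value of each of them at $1$ is a product of numbers $1-\zeta'$ with $\zeta'$ of $p$-power order, so it lies in $\fp$. Therefore $\#J(\chi)\le v_\fp(\Theta(1))\le v_p(C)$.

\emph{The odd case.} Here $\cO=\bZ$, and we take $C=e_0|C_0|$. By (\ref{small}) and Proposition \ref{heeglift} there is a Heegner point $P\in E(H)$ with
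\[
v_p\big(\lambda(P_\eta^+)\big)\le v_p(C_0).
\]
In particular $P_\eta$ has infinite order, so $0\notin J(\chi)$. Let $\Cl_K$ act on $E(H)$ by $\tau*W=\eta(\tau)W^\tau$. Put $P'=\sum_{\tau\in\ker\chi}\tau*P$, and let $Y$ denote the action of an element on which $\chi$ takes the value $\zeta$. With $\Phi_{p^i}$ the cyclotomic polynomials, we have
\[
(Y^{p^a}-1)P'=0,\qquad P_\eta=\prod_{i=1}^a\Phi_{p^i}(Y)\,P' .
\]

Let $i\in J(\chi)$. By Theorem \ref{GZ}, the component of $P'$ in $E(H)\otimes\bC$ for some eigenvalue of $Y$ of order $p^i$ vanishes. Since $P'$ is a rational vector, the same holds for all eigenvalues of order $p^i$. Put
\[
W:=\prod_{1\le i\le a,\ i\notin J(\chi)}\Phi_{p^i}(Y)\,P' .
\]
Then $(Y-1)W$ is torsion. By Lemma \ref{torsion}, the point $e_0W$ is fixed by $Y$. It is also fixed by $\ker\chi$ under the action $*$, so $\Gal(\overline\bQ/K)$ acts on it through $\chi_d$. Since $\Phi_{p^i}(1)=p$, we obtain
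\[
e_0P_\eta=p^{\#J(\chi)}\,e_0W,\qquad\text{and hence}\qquad e_0\,\lambda(P_\eta^+)=p^{\#J(\chi)}\,\lambda\big((e_0W)^+\big).
\]
Therefore $\#J(\chi)\le v_p(e_0C_0)=v_p(C)$.
\end{proof}

\subsection{Twists of fixed order and ranks over Hilbert $p$-class fields}\

We can now prove the main theorem.

\begin{thm}\label{main}
\
\begin{quote}
\emph{(1)} Let $f$ be a newform of weight $2k$ and trivial character which has sign $+1$ over some imaginary quadratic field. For all but finitely many prime powers $n$, there are infinitely many imaginary quadratic fields $K$ with a character $\chi$ of $\Cl_K$ of order $\lcm(2,n)$ such that
\[
L(f/K,\chi,k)\neq0 .
\]
If $L(f,k)\neq0$, the same holds for characters of order $n$.
\end{quote}
\begin{quote}
\emph{(2)} Let $E$ be any elliptic curve over $\bQ$. For all but finitely many prime powers $n$, there are infinitely many imaginary quadratic fields $K$ with a character $\chi$ of $\Cl_K$ of order $\lcm(2,n)$ such that
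\[
\mathrm{ord}_{s=1}L(E/K,\chi,s)=1 .
\]
If $L(E,s)$ has a simple zero at $s=1$, the same holds for characters of order $n$.
\end{quote}
\end{thm}

\begin{proof}
Choose $d$ as in the even case for (1) and as in the odd case for (2), and let $C$ be given by Proposition \ref{few}. Call a prime power $p^i>1$ \emph{exceptional} if only finitely many fields $K$ have a good character of order $p^i$. We claim that at most $v_p(C)$ powers of $p$ are exceptional.

Suppose that there are $v_p(C)+1$ exceptional powers of $p$, and let $p^a$ be the largest of them. Only finitely many fields have a good character of one of these orders. By Proposition \ref{few} there is a field $K$ outside this finite set with a character $\chi$ of order $p^a$ such that $\#J(\chi)\le v_p(C)$. But $J(\chi)$ contains all the $v_p(C)+1$ exponents. This proves the claim. So there are only finitely many exceptional prime powers.

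If $d=1$, then $\eta$ is trivial, and we obtain the statements about characters of order $n$. In general, Theorem \ref{twists}(1) lets us choose $d\neq1$. Then $\eta$ has order $2$ for all but at most one $K$. If $\chi$ is a good character of prime power order $n>2$, then $\eta\chi$ has order $\lcm(2,n)$, and its twist has the required order of vanishing.
\end{proof}

\begin{cor}\label{MW}
Let $E/\bQ$ be an elliptic curve without complex multiplication. Assume either that
\begin{quote}
\emph{(a)} $L(E,1)\neq0$ and $E$ has sign $+1$ over some imaginary quadratic field, or that

\emph{(b)} $L(E,s)$ has a simple zero at $s=1$.
\end{quote}
For all but finitely many primes $p$ and for every $n\ge1$, there are infinitely many imaginary quadratic fields $K$ with an ideal class of order $n$ whose Hilbert $p$-class field $H_p$ satisfies
\[
\mathrm{rank}\,E(H_p)=\mathrm{ord}_{s=1}L(E/H_p,s)=
\begin{cases}0&\text{in case \emph{(a)}},\\ [H_p:K]&\text{in case \emph{(b)}}.\end{cases}
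\]
\end{cor}

\begin{proof}
Apply Proposition \ref{few} with $d=1$ and $p\nmid C$. Then every character $\chi$ of $\Gal(H_p/K)$ is good, which gives the order of vanishing. In case (a), the $\chi$-part of $E(H_p)\otimes\bC$ is zero because $L(E/K,\chi,1)\neq0$ (see \cite[Theorem A]{Nek}). In case (b), it has dimension one because $P_\chi\neq0$ (see \cite{BD}).
\end{proof}

\begin{rmk}\label{limits}
Theorem \ref{main} does not cover orders which are not of the form $p^a$ or $2p^a$, nor the finitely many exceptional prime powers. For odd orders it needs $L(f,s)$ itself to have the order of vanishing that we want for the twist. Some condition on signs is needed in part (1): in level one, every $L(f/K,\chi,s)$ has sign $-1$.
\end{rmk}

\end{document}
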